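# A Gromov-Witten/Hurwitz correspondence for hyperbolic four-manifolds

Claude

*Autonomous unpublished manuscript*

## Chapter 1. Introduction

Okounkov and Pandharipande [OP] showed that the Gromov-Witten theory of a curve is governed by Hurwitz numbers, and Johnson's thesis [J] began the extension to one dimensional stacks. The Virasoro constraints that motivated this extension have since been proved for orbifold curves [HJ+], and a proof for all smooth projective varieties has been announced [LW]. The link with Hurwitz theory raises a further question. Hurwitz numbers count surface subgroups of the fundamental group of the target. Do Gromov-Witten invariants count surface subgroups of hyperbolic manifolds of higher dimension? We show that in dimension four they do, and give the correspondence in closed form in every genus.

### 1.1 Gromov-Witten Theory and Surface Subgroups

Let $C$ be a curve of genus $h\ge2$. When $2g-2=d(2h-2)$, every stable map to $C$ of genus $g$ and degree $d$ is an unramified cover. The Gromov-Witten invariant is then $\sum_G 1/[N(G):G]$, summed over conjugacy classes of index $d$ subgroups of $\pi_1C$.

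Now let $M$ be a closed oriented hyperbolic four-manifold, with fundamental group $\Gamma$. Its twistor space $Z$ is the two-sphere bundle of positive orthogonal complex structures on $TM$. In dimension two the same construction returns the curve. The six-manifold $Z$ is symplectic, with $c_1=0$ and $\pi_1Z=\Gamma$ [R, FP1].

A *surface subgroup* will mean a conjugacy class of subgroups $G\subset\Gamma$ isomorphic to the fundamental group of a closed surface of genus $g\ge2$, together with an orientation. A genus $g$ stable map to $Z$ has *type* $G$ if it induces an orientation preserving isomorphism onto $G$. We normalize degrees so that a twistor fiber has degree one, and package the virtual counts of maps of type $G$ as
$$GW_G(q)=\sum_{d\in\frac12\mathbb Z}GW_{G,d}\,q^d .$$

Let $N^+(G)$ be the part of the normalizer that preserves the orientation of $G$, and put $A_G=N^+(G)/G$. Let $w(G)\in\mathbb Z/2$ be the value of $w_2(M)$ on the surface. Our main result is:

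**Theorem.** *For every surface subgroup $G$ of genus $g$,*
$$GW_G(q)=(-1)^{g-1+w(G)}\,\big(q^{1/2}-q^{-1/2}\big)^{2-2g}\,P_G(q),$$
*where $P_G$ is a Laurent polynomial in $q^{1/2}$, and $P_G(1)$ is the rational Euler characteristic $\chi(A_G)$.*

The right side is expanded in increasing powers of $q$. If $G$ is convex cocompact then $A_G$ is finite, and $P_G(1)=1/[N^+(G):G]$ is exactly the Hurwitz weight. So every such subgroup is detected by infinitely many nonzero Gromov-Witten invariants, and it is counted by the leading coefficient of a pole at $q=1$.

### 1.2 Minimal Surfaces

The polynomial $P_G$ has a geometric meaning. For an immersed minimal surface $\Sigma$, write $\operatorname{ind}\Sigma$ for its Morse index and $e(\Sigma)$ for the Euler number of its normal bundle.

**Theorem.** *For a generic metric near the hyperbolic one,*
$$P_G(q)=\sum_\Sigma\frac{(-1)^{\operatorname{ind}\Sigma}}{|\operatorname{Aut}\Sigma|}\,q^{-e(\Sigma)/2},$$
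*where the sum runs over the finitely many minimal surfaces of type $G$.*

In particular, the signed number of minimal surfaces with given type and normal Euler number is a symplectic invariant of $Z$. Both theorems hold for the wider class of admissible metrics defined in Section 2.1.

We do not treat maps that fail to be injective on $\pi_1$. The theorems therefore determine the incompressible part of the Gromov-Witten potential, and not all of it.

### 1.3 Background on earlier work

Eells and Salamon [ES] found an almost complex structure on $Z$ whose nonvertical holomorphic curves are the Gauss lifts of minimal surfaces. Reznikov [R] found the symplectic form. Fine and Panov [FP1, FP2] combined the two and studied the resulting symplectic manifolds, and Evans [Ev] computed genus zero invariants of twistor spaces.

Fine [F] proved that the count of minimal discs in $\mathbb H^4$ filling a knot is a knot invariant. He proposed that minimal surface counts in all genera are Gromov-Witten invariants, related through the work of Ekholm and Shende [EkS] to the HOMFLYPT polynomial, and he noted the obstacle presented by bubbling and nodes. As far as we know, no higher genus invariant of a closed hyperbolic twistor space has been computed before.

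Two earlier ideas lie behind the value $P_G(1)$. Signed counts of minimal surfaces go back to Tromba [T] and White [W1]. Hořava [Ho] proposed a string theory that computes Euler characteristics of spaces of minimal maps. Our pole is also parallel to the conifold singularity of Ghoshal and Vafa [GV], whose coefficient is the Euler characteristic of $\mathcal M_g$.

### 1.4 Overview of the present work

The difficulty is that the Eells-Salamon structure is never generic. Every twistor fiber is holomorphic, so any tree of covers of fibers can be attached to a Gauss lift at any point. Each minimal surface thus contributes to infinitely many degrees, through moduli spaces of excess dimension.

We show that these spheres multiply the contribution by exactly $(1-q)^{2-2g}$. If the metric near $\Sigma$ is invariant under rotation of the normal bundle, this follows from localization. A general metric can be deformed to such a metric while keeping $\Sigma$ minimal, and the contribution changes sign each time an eigenvalue of the Jacobi operator crosses zero. Finally, Morse theory on Teichmüller space sums the signs.

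### 1.5 Detailed Outline

Chapter 2 recalls twistor spaces and defines the contribution of a minimal surface. Chapter 3 computes this contribution in the symmetric case, and Chapter 4 reduces the general case to that one. Chapter 5 proves the main theorems and recovers Hurwitz numbers. The proofs of four technical lemmas are collected in Chapter 6.

## Chapter 2. Twistor spaces and their Gromov-Witten theory

### 2.1 Twistor Background

Let $(X,h)$ be an oriented Riemannian four-manifold, with twistor space $\pi:Z(X)\to X$. The vertical tangent space $V_j$ at $j\in Z(X)$ consists of the self-dual skew endomorphisms $a$ with $aj=-ja$. Every nonzero such $a$ is invertible.

The Eells-Salamon structure $J(h)$ acts by $j$ on the Levi-Civita horizontal space $H=\pi^*TX$, and by $a\mapsto-ja$ on $V$. One has $\det H\cong V^{-1}$, so $c_1(Z(X))=0$. The *degree* of a curve is half the degree of $V$ on it.

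We identify the twistor spaces of two metrics using the positive self-adjoint isometry between the metrics. At a point of $X$, the structure $J(h)$ depends only on the 1-jet of $h$.

An oriented two-plane is a complex line for exactly one $j$. So an oriented immersed surface $\Sigma$ has a *Gauss lift* $\Sigma^+$ in $Z(X)$. We write $\Sigma^-$ for the lift of the opposite orientation.

**Proposition 2.1** ([ES]). *A nonvertical $J(h)$-holomorphic curve projects to a branched minimal surface. An immersed surface is minimal if and only if its Gauss lift is holomorphic.*

*Proof.* Let $f$ be a map to $Z(X)$ and put $u=\pi f$. In a complex coordinate $x+iy$, the map $f$ is holomorphic when $u_y=fu_x$ and $\nabla_yf=-f\nabla_xf$. The first equation makes $u$ weakly conformal. Differentiating it gives
$$\nabla_xu_x+\nabla_yu_y=(\nabla_yf+f\nabla_xf)\,u_x. \tag{2.1}$$
So where $u_x\neq0$, the second equation is equivalent to harmonicity. ∎

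Let $\Sigma$ be immersed of genus $g$, with normal bundle $N$ of Euler number $e$. Along $\Sigma^+$, a vertical vector is determined by the antilinear map $T\Sigma\to N$ that it induces. Hence
$$H=T\Sigma\oplus N,\qquad V\cong K_\Sigma\otimes N^{-1},\qquad \deg\Sigma^+=g-1-e/2. \tag{2.2}$$

The Reznikov form $\omega$ is the curvature form of the natural connection on $V$. It represents a positive multiple of $c_1(V)$. Call a metric on a closed manifold $M$ *admissible* if it has negative sectional curvature and $\omega$ tames $J(h)$. This is a $C^2$-open condition, and hyperbolic metrics satisfy it [FP1]. Nearby admissible metrics give deformation equivalent symplectic forms.

### 2.2 Virtual counts

Let $Y$ be a six-manifold with $c_1=0$, not necessarily compact, and let $J$ be tamed by a symplectic form. A compact open subset $\mathcal K$ of the space of unmarked stable maps has a virtual count $\#\mathcal K\in\mathbb Q$. We use the following standard properties of this count [FO, HS]; for the third see [CL, Hi], following [GP]. The constructions take place in an arbitrarily small neighborhood of $\mathcal K$. Orientations come from deforming the linearized operator linearly to its complex linear part.

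**(V1)** The count is additive, and is independent of the taming form. If a local isomorphism of targets presents $\mathcal K$ as the stack quotient of $\mathcal K'$ by a finite group $A$, then $\#\mathcal K=\#\mathcal K'/|A|$.

**(V2)** The count is constant in compact open families over an interval of tamed structures.

**(V3)** If a Hamiltonian circle action preserves $J$ and $\mathcal K$, then
$$\#\mathcal K=\sum_F\int_{[F]^{\rm vir}}\frac1{e(N_F^{\rm vir})},$$
summed over the fixed components. If $F$ is a smooth orbifold whose tangent space is the weight zero part of the deformation space, then $[F]^{\rm vir}$ is the Euler class of the weight zero obstruction bundle.

The domain of a stable map of type $G$ is a smooth genus $g$ curve with trees of spheres attached. Having type $G$ is clearly an open condition. It is also closed, because an essential vanishing cycle would lie in the kernel on $\pi_1$. So for an admissible metric, the maps of type $G$ and degree $d$ form a compact open set. Its count is $GW_{G,d}$.

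### 2.3 The contribution of a minimal surface

Let $\Sigma$ be a closed oriented immersed minimal surface of genus $g\geq2$. Pull the metric back to a small normal disc bundle $U\to\Sigma$, and regard $\Sigma$ as the zero section. Put $P=\pi^{-1}(\Sigma)\subset Z(U)$.

Let $\mathcal M_k(\Sigma)$ be the compact space of genus $g$ stable maps made of $\Sigma^+$ and vertical trees of total degree $k$. The next lemma says that these trees can never be smoothed into the main component.

**Lemma 2.2.** *Suppose $h_\nu\to h$ smoothly, and that $J(h_\nu)$-stable maps $f_\nu$ converge to $f\in\mathcal M_k(\Sigma)$. Then for large $\nu$ we have $f_\nu\in\mathcal M_k(\Sigma_\nu)$, where the $\Sigma_\nu$ are immersed $h_\nu$-minimal surfaces converging smoothly to $\Sigma$.*

Suppose that $\Sigma$ is an isolated minimal surface and that $J(h)$ is tamed near $P$. Then $\mathcal M_k(\Sigma)$ is open, and we define the *contribution*
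$$c(\Sigma)=\sum_{k\ge0}\#\mathcal M_k(\Sigma)\,q^k .$$
Lemma 2.2 and (V2) give at once:

**Corollary 2.3.** *Let $h_\tau$, $0\le\tau\le1$, be a path of metrics. Let $\mathcal S$ be a compact open subset of the set of pairs $(\tau,\Sigma')$ with $\Sigma'$ immersed and $h_\tau$-minimal. Suppose $J(h_\tau)$ is tamed over a neighborhood of the surfaces of $\mathcal S_\tau$, and that $\mathcal S_0$ and $\mathcal S_1$ are finite. Then the sums of the contributions over $\mathcal S_0$ and over $\mathcal S_1$ agree.*

Call $\Sigma$ *nondegenerate* if its Jacobi operator is invertible. By the implicit function theorem, Corollary 2.3 shows that $c$ is constant along a path of nondegenerate surfaces. The next two chapters prove the following local statement.

**Theorem 2.4.** *If $\Sigma$ is nondegenerate and $J(h)$ is tamed near $P$, then*
$$c(\Sigma)=(-1)^{\operatorname{ind}\Sigma+g-1+e}\,(1-q)^{2-2g}.$$

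## Chapter 3. Localization

In this chapter we assume in addition that $h$ is invariant under the circle that rotates $N$. Averaging makes the taming form invariant. The action is Hamiltonian near $P$, since the fixed curve $\Sigma^+$ carries all of $H_1(P)$. Write $t$ for the equivariant parameter.

### 3.1 Fixed loci

The fixed set in $Z(U)$ is $\Sigma^+\sqcup\Sigma^-$. By (2.2), the weights on $T\Sigma$, $N$, $V$ are $0,t,-t$ along $\Sigma^+$. Along $\Sigma^-$ they are $0,-t,t$.

A fixed map in $\mathcal M_k(\Sigma)$ has a *body*, made of $\Sigma^+$ and the contracted trees attached to it. It also has some number $n$ of *tails*. Each tail lies in a single fiber and begins with a noncontracted component. The noncontracted components of a tail, called *edges*, are covers of the fiber totally ramified at the two fixed points.

The body, marked at the $n$ attaching points, moves in the Fulton-MacPherson space $\Sigma[n]=\overline{\mathcal M}_{g,n}(\Sigma,1)$. This space is smooth and unobstructed. Up to a finite group, each fixed component is the product of $\Sigma[n]$ with spaces $\overline{\mathcal M}_{0,m}$ for the contracted parts of the tails.

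### 3.2 The obstruction bundle

Let $f:S\to\pi^{-1}(x)$ be an edge of degree $k$. The linearized operator preserves $V$, where it is the surjective operator $\bar\partial$ on $\mathcal O(2k)$. Because $\pi f$ is constant, the operator induced on the quotient $H$ is
$$D\xi=d\xi+f\circ d\xi\circ i,\qquad \xi:S\to T_xU .$$
If $D\xi=0$, then (2.1), applied in flat space, shows that $\xi$ is harmonic. So $\ker D$ is the space $T_xU$ of constants.

The operator $D$ is only real linear. Let $D^{\mathbb C}$ be its complex linear part. The bundle $H$ has degree $-2$ on the fiber. The factor $SU(2)\subset SO(4)$ that fixes the fiber pointwise acts irreducibly on $H$, so $H\cong\mathcal O(-1)^{\oplus2}$. Thus $D^{\mathbb C}$ has no kernel. From the weights at the two fixed points, its cokernel $H^1(S,f^*H)$ has weights
$$\pm\, it/k,\qquad 0<i<k, \tag{3.1}$$
each with multiplicity one. In particular $D^{\mathbb C}$ is invertible in weight zero.

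**Lemma 3.1.** *In weight zero, the kernel and cokernel of $D$ are both $T_x\Sigma$. As $x$ varies, both form the bundle $T\Sigma$, and its complex orientation on each induces the standard orientation of $\det D$.*

*Proof.* The kernel is the invariant part of $T_xU$, namely $T_x\Sigma$.

The operators $D$ and $D^{\mathbb C}$ commute with a second circle, which rotates $T_x\Sigma$ and fixes $N_x$. Both circles lift to $S$ after passing to finite covers. The deck transformations of $f$ lie in the lift of the first circle, so the second circle itself acts on sections of weight zero.

The product of the two half turns is $-1\in SO(4)$, which acts trivially on the fiber and by $-1$ on $T_xU$. Hence the half turn of the second circle acts by $-1$ on sections of weight zero, and all weights of the second circle there are odd.

Give these spaces of sections the complex structure in which those weights are positive. Every operator on the segment from $D^{\mathbb C}$ to $D$ is linear for this structure, and $D^{\mathbb C}$ is invertible. Therefore $\det D$ has the complex orientation, and the equivariant index vanishes. So the cokernel is isomorphic to the kernel as a complex representation of the second circle. The associated bundle over $\Sigma$ is $T\Sigma$. ∎

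At a node of a tail, the weight zero matching condition is an equation in $T_x\Sigma$. On each edge or contracted component, the constants $T_x\Sigma$ map isomorphically onto this space. Since a tail is a tree, all of these conditions are transverse, and the tail has no deformations beyond those listed in Section 3.1. Nodes of weight zero occur only within the body or between contracted components, and they are smoothed inside the fixed locus.

So the last part of (V3) applies. By the normalization sequence, the obstruction bundle is the sum of the cokernels on the edges. If the $i$th tail has $E_i$ edges, its Euler class is
$$\prod_{i=1}^n\operatorname{ev}_i^*c_1(T\Sigma)^{E_i}.$$
This vanishes unless every tail is a single edge. In that case it is a class of top degree on $\Sigma[n]$, with integral $(2-2g)^n$.

### 3.3 The virtual normal bundle

Because the obstruction class has top degree, we need only the weights of $N^{\rm vir}$. These may be computed from the complex linear operators.

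The body contributes the indices of $N$ and $V$ on $\Sigma$. These are $e+1-g$ and $g-1-e$, with weights $t$ and $-t$. Its factor in $1/e(N^{\rm vir})$ is therefore
$$(-1)^{g-1+e}. \tag{3.2}$$

A tail consisting of one edge of degree $k$ contributes the following.

| Source | Factor in $1/e(N^{\rm vir})$ |
|---|---|
| vertical deformations | $\big[(-1)^k\,k!^2\,(t/k)^{2k}\big]^{-1}$ |
| horizontal obstructions (3.1) | $(-1)^{k-1}(k-1)!^2\,(t/k)^{2k-2}$ |
| matching at the node | $-t^2$ |
| smoothing the node | $(-t/k)^{-1}$ |
| automorphism moving the free end | $t/k$ |

The product of these factors is $-1$. The deck group of the edge gives a further factor $1/k$.

### 3.4 Global localization contributions

**Proposition 3.2.** *If the metric is rotation invariant, then $c(\Sigma)=(-1)^{g-1+e}(1-q)^{2-2g}$.*

*Proof.* Sum over $n$ and over the degrees of the $n$ edges, dividing by $n!$ for their ordering. By (3.2) and the table,
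$$c(\Sigma)=(-1)^{g-1+e}\sum_{n\ge0}\frac1{n!}\Big(-(2-2g)\sum_{k\ge1}\frac{q^k}{k}\Big)^n .$$
The sum is $\exp\big((2-2g)\log(1-q)\big)$. ∎

## Chapter 4. Deformation to the symmetric case

We return to a general metric $h$ as in Theorem 2.4, and write $L$ for the Jacobi operator of $\Sigma$. We write $n\in N$ for a point of $U$, and shrink $U$ whenever necessary.

### 4.1 Changing the Jacobi operator

For a symmetric endomorphism $C$ of $N$, put
$$h_C=\exp\big(\tfrac12\langle Cn,n\rangle\big)\,h .$$
This multiplies the area element of a surface by the same exponential. So $\Sigma$ is still minimal, and its Jacobi operator is $L+C$. The 1-jet of the metric along $\Sigma$ is unchanged, so $J(h_C)$ is still tamed near $P$. When $L+C$ is invertible, write $c(C)$ for the contribution of $\Sigma$.

Say that a path $C_\tau$ has a *simple crossing* at $\tau_0$ if the kernel of $L+C_{\tau_0}$ is spanned by one section $\varphi$, and
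$$a=\int_\Sigma\langle\dot C_{\tau_0}\varphi,\varphi\rangle\ne0 .$$
The index changes by one at a simple crossing.

**Lemma 4.1.** *Any two $C$ for which $L+C$ is invertible are joined by a path along which $L+C_\tau$ is invertible except at finitely many simple crossings.*

**Lemma 4.2.** *The contribution $c(C_\tau)$ changes sign at a simple crossing.*

*Proof.* Take $\tau_0=0$ and $\int|\varphi|^2=1$. Consider the metrics
$$h_{\tau,s}=\exp\Big(\tfrac12\langle C_\tau n,n\rangle+\tfrac\mu3\langle\varphi,n\rangle^3-s\langle\varphi,n\rangle\Big)\,h ,$$
where $\mu$ is a constant to be chosen. For small $\tau$ and $s$, one symplectic form tames all of the $J(h_{\tau,s})$ on a fixed neighborhood of $P$. At $s=0$ the Jacobi operator of $\Sigma$ does not depend on $\mu$. So for $\tau\ne0$ the contribution of $\Sigma$ is still $c(C_\tau)$.

Apply Lyapunov-Schmidt reduction to the minimal surface equation for graphs of sections $n$, with coordinate $x=\int\langle\varphi,n\rangle$. The minimal surfaces near $\Sigma$ correspond to the zeros of a smooth function $F(x,\tau,s)$, and the nondegenerate ones to the zeros with $F_x\neq0$. We have $F(0,\tau,0)=0$. At the origin,
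$$F_x=0,\qquad F_s=-1,\qquad F_{x\tau}=a,\qquad F_{xx}=b+2\mu\int|\varphi|^6 ,$$
where $b$ does not depend on $\mu$. Choose $\mu$ so that $F_{xx}\neq0$.

Solving for $s$ identifies the set of solutions with a disc in the $(x,\tau)$ plane. The degenerate solutions form a smooth arc through the origin, transverse to both axes. The contribution is constant on each of the two sides of this arc.

On the line $\tau=0$, the function $s(x)$ has a nondegenerate critical point at $x=0$. So as $s$ passes through $0$, two solutions, one from each side, meet and disappear. By Corollary 2.3 the two constants sum to zero.

The line $x=0$ consists of $\Sigma$ itself with the metrics $h_{\tau,0}$, and it crosses from one side to the other. ∎

### 4.2 Straightening the metric

**Lemma 4.3.** *Let $h'$ be a metric on $U$ that equals $h$ at the points of $\Sigma$, and for which $\Sigma$ is minimal. Then $J(h')$ is tamed by a symplectic form near $P$.*

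*Proof of Theorem 2.4.* Choose a metric connection on $N$. Together with the metrics that $h$ induces on $\Sigma$ and $N$, it defines a rotation invariant metric $h^1$ on $U$. This metric equals $h$ along $\Sigma$, and $\Sigma$ is totally geodesic for it.

Put $h^\tau=(1-\tau)h+\tau h^1$. Among metrics with the same values along $\Sigma$, the second fundamental form is an affine function of the metric. So $\Sigma$ is minimal for every $h^\tau$.

Choose $\lambda$ so large that all of the corresponding Jacobi operators become positive after adding $\lambda$. Then $\Sigma$ is nondegenerate for all of the metrics $e^{\lambda|n|^2/2}h^\tau$. Their almost complex structures are tamed near $P$ by Lemma 4.3. Taming is an open condition, so finitely many forms suffice along the path.

The last metric in this path is rotation invariant. Corollary 2.3 and Proposition 3.2 therefore give
$$c(\lambda\cdot\mathrm{id})=(-1)^{g-1+e}(1-q)^{2-2g}.$$

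Join $C=0$ to $C=\lambda\cdot\mathrm{id}$ by Lemma 4.1. The number of crossings has the parity of $\operatorname{ind}\Sigma$, and Lemma 4.2 completes the proof. ∎

## Chapter 5. Surface subgroups and Hurwitz numbers

### 5.1 Generic metrics

Let $M$ be closed with an admissible metric. Call the metric *regular* for $G$ if every branched minimal surface of type $G$ is immersed and nondegenerate. We use two known results, valid for a generic metric on a closed four-manifold.

* Every prime closed branched minimal surface, orientable or not, is immersed (Moore [Mo]). Here prime means that it is not a nontrivial branched cover of another one.
* No closed immersed minimal surface, multiply covered or not, has a nonzero normal Jacobi field (White [W1, W2]).

**Lemma 5.1.** *A generic metric is regular for every $G$.*

*Proof.* A branched minimal surface factors through a prime one by a branched cover [GOR]. It suffices to show that this cover is unbranched when it is injective on $\pi_1$.

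Passing to the orientation cover of the target if necessary, write it as $\Sigma\to\Sigma'$, of degree $\delta$ with $b$ branch points. The image of $\pi_1\Sigma$ has index $\delta'\le\delta$, and injectivity gives $\chi(\Sigma)=\delta'\chi(\Sigma')$. By Riemann-Hurwitz, $b=(\delta-\delta')\chi(\Sigma')\le0$. ∎

### 5.2 Morse theory on Teichmüller space

Fix an oriented isomorphism of the fundamental group of a genus $g$ surface with $G$. The centralizer of $G$ in $\Gamma$ is trivial. So the stabilizer of the resulting homotopy class of maps in the mapping class group is $A_G$.

For each point of Teichmüller space $\mathcal T_g$, this homotopy class contains a unique harmonic map [EeS, Ha]. Let $E:\mathcal T_g\to\mathbb R$ be its energy. The function $E$ is smooth and $A_G$-invariant. Its critical points are the marked branched minimal surfaces of type $G$ [SY, SU], and the stabilizer of a critical point is $\operatorname{Aut}\Sigma$.

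**Lemma 5.2.** *The function $E$ is proper on $\mathcal T_g/A_G$. If the metric is regular for $G$, then $E$ has finitely many critical orbits. Each is nondegenerate, with index equal to $\operatorname{ind}\Sigma$.*

Let $A'\subset A_G$ be a torsion free subgroup of finite index. One exists because the mapping class group is virtually torsion free. Then $\mathcal T_g/A'$ is an aspherical manifold. It carries a proper nonnegative Morse function with finitely many critical points, so it has the homotopy type of a finite complex. Thus $\chi(A_G)=\chi(A')/[A_G:A']$ is defined, and
$$\sum_\Sigma\frac{(-1)^{\operatorname{ind}\Sigma}}{|\operatorname{Aut}\Sigma|}=\chi(A_G). \tag{5.1}$$

### 5.3 Proof of the correspondence

**Theorem 5.3.** *Let $M$ be a closed oriented four-manifold with an admissible metric, and let $G$ be a surface subgroup of genus $g$. Then*
$$GW_G(q)=(-1)^{g-1+w(G)}\big(q^{1/2}-q^{-1/2}\big)^{2-2g}P_G(q)$$
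*for a Laurent polynomial $P_G$ in $q^{1/2}$ with $P_G(1)=\chi(A_G)$. If the metric is regular for $G$, then*
$$P_G(q)=\sum_\Sigma\frac{(-1)^{\operatorname{ind}\Sigma}}{|\operatorname{Aut}\Sigma|}\,q^{-e(\Sigma)/2}.$$

*Proof.* By Lemma 5.1 and deformation invariance, we may assume that the metric is regular.

Harmonic spheres in a negatively curved manifold are constant. So by Proposition 2.1, a stable map of type $G$ consists of the Gauss lift of a minimal surface $\Sigma$ of type $G$, together with vertical trees. The moduli space in degree $d$ is therefore the finite disjoint union
$$\coprod_\Sigma\big[\mathcal M_{d-\deg\Sigma^+}(\Sigma)\big/\operatorname{Aut}\Sigma\big].$$

By (V1), (2.2) and Theorem 2.4,
$$GW_G(q)=\sum_\Sigma\frac{(-1)^{\operatorname{ind}\Sigma+g-1+e(\Sigma)}}{|\operatorname{Aut}\Sigma|}\;q^{\,g-1-e(\Sigma)/2}\,(1-q)^{2-2g}.$$
Now $e(\Sigma)\equiv w(G)\pmod2$, and
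$$q^{g-1}(1-q)^{2-2g}=(q^{1/2}-q^{-1/2})^{2-2g}.$$
This gives the formula for $P_G$, and (5.1) gives its value at $q=1$. ∎

### 5.4 Consequences

Expanding the pole at $q=1$ gives the first consequence.

**Corollary 5.4.** *For large $d\in\frac12w(G)+\mathbb Z$, the invariant $GW_{G,d}$ is a polynomial in $d$ of the form*
$$GW_{G,d}=(-1)^{g-1+w(G)}\,\chi(A_G)\,\frac{d^{\,2g-3}}{(2g-3)!}+O(d^{\,2g-4}).$$
*If $\chi(A_G)\ne0$, then every tame almost complex structure on $Z$ has stable maps of type $G$ in all of these degrees.*

Reversing the orientation of $M$ changes the sign of $e$. So for hyperbolic $M$, the invariants of its two twistor spaces are exchanged by $q\mapsto q^{-1}$, as they would be under a flop.

For a large class of subgroups, the polynomial $P_G$ is constant.

**Corollary 5.5.** *Let $M$ be hyperbolic. Suppose $G$ can be deformed to a Fuchsian group through convex cocompact subgroups of $SO(4,1)$. Then $P_G=1/[N^+(G):G]$.*

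*Proof.* The space of maps of type $G$ to $Z$ is the quotient by the finite group $A_G$ of the corresponding space for $Z(\mathbb H^4/G)$.

Along the deformation, minimal surfaces stay in the convex cores, which form a compact family. So by Gromov compactness and (V2), we may compute with a Fuchsian group in $SO(2,1)$.

For a Fuchsian group the convex core is a totally geodesic surface, and it is the only minimal surface of the given type. Its normal bundle is trivial and its Jacobi operator is positive. Theorem 2.4 then gives the polynomial $1$ for $Z(\mathbb H^4/G)$, and (V1) gives the result. ∎

This applies to every quasi-Fuchsian subgroup of a closed totally geodesic hypersurface in $M$. Each such hypersurface contains infinitely many, by Kahn and Markovic [KM].

Finally we recover the Hurwitz numbers with which we began. Suppose that the stabilizer $\Gamma_C\subset\Gamma$ of an oriented hyperbolic plane is cocompact, with quotient $C$ of genus $h$. An element of $\Gamma$ that conjugates one finite index subgroup of $\Gamma_C$ to another, preserving orientation, lies in $\Gamma_C$.

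For such subgroups the normal bundle is flat, so $w(G)=0$. Also $\mathbb H^4/G$ deforms to a Fuchsian quotient by deforming the holonomy of this flat bundle, unless its class in $\operatorname{Hom}(G,SO(2))$ fails to be connected to the trivial one; and that space is a torus. So Corollary 5.5 applies. The Frobenius formula for the number of unramified covers now gives:

**Corollary 5.6.** *Summing over conjugacy classes of finite index subgroups of $\Gamma_C$,*
$$\exp\Big(\sum_G y^{[\Gamma_C:G]}\,u^{2g(G)-2}\,GW_G(q)\Big)=\sum_\lambda\Big(\frac{|\lambda|!}{\dim\lambda}\Big)^{2h-2}\Big(y\,\Big(\frac{-u^2q}{(1-q)^2}\Big)^{h-1}\Big)^{|\lambda|},$$
*where $\lambda$ runs over all partitions.*

The right side is the partition function of the curve $C$ in [OP], with no insertions and a rescaled genus variable.

## Chapter 6. Proofs of Technical Lemmas

### 6.1 Bubbles do not smooth: Lemma 2.2

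The domain of $f$ stabilizes to the smooth curve $\Sigma$. So for large $\nu$, the domain of $f_\nu$ is a smooth genus $g$ curve $S_\nu$ with trees attached, and $S_\nu\to\Sigma$ in moduli. The map $u_\nu=\pi f_\nu$ is harmonic on each component.

The map $\pi f$ is constant on each tree of $f$. Gromov convergence therefore has two consequences.

First, $u_\nu$ sends each rational component into a small ball. By the maximum principle it is constant there.

Second, $u_\nu|_{S_\nu}$ converges uniformly to the immersion of $\Sigma$. Uniformly convergent harmonic maps converge smoothly, by the gradient estimate for harmonic maps of small oscillation.

So $u_\nu|_{S_\nu}$ is an immersion for large $\nu$, and $f_\nu|_{S_\nu}$ is its Gauss lift. These lifts converge to $\Sigma^+$, so they have the same degree as $\Sigma^+$. The vertical trees of $f_\nu$ thus have total degree $k$. ∎

### 6.2 Simple crossings: Lemma 4.1

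Suppose $L+C_0$ has kernel $W$ of dimension $m$. For $C$ near $C_0$, Lyapunov-Schmidt reduction identifies the kernel of $L+C$ with the kernel of a symmetric form on $W$. This form depends smoothly on $C$. Its derivative at $C_0$ in the direction $C'$ is
$$(\varphi,\varphi')\mapsto\int\langle C'\varphi,\varphi'\rangle .$$

If $m=1$, this derivative is nonzero, so the degenerate operators form a smooth hypersurface near $C_0$. A transverse intersection with it is a simple crossing.

If $m\ge2$, take independent $\varphi,\varphi'\in W$. The functionals $\int\langle C'\varphi,\varphi\rangle$ and $\int\langle C'\varphi',\varphi'\rangle$ are independent. Otherwise $\varphi\otimes\varphi$ would be a constant multiple of $\varphi'\otimes\varphi'$. Then $\varphi$ would be a constant multiple of $\varphi'$ on an open set, contradicting unique continuation. So near $C_0$, the operators with kernel of dimension $m$ lie in a submanifold of codimension two.

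By Sard's theorem, a generic path avoids these countably many submanifolds and is transverse to the hypersurface. ∎

### 6.3 Taming forms: Lemma 4.3

Let $\sigma$ be the pullback to $P$ of a symplectic form that tames $J(h)$. We first check that $\sigma$ is positive on the $J(h')$-complex lines tangent to $P$.

At a point off $\Sigma^\pm$, the plane $T\Sigma$ contains no complex line, so the only such line is $V$. At a point of $\Sigma^\pm$ we have $TP=V\oplus T\Sigma^\pm$. Both summands are complex for both structures by Proposition 2.1, and the two structures agree on each summand. This proves the claim.

Next consider a subspace $W$ of a complex vector space $T$. Let $\sigma$ be a two-form on $W$ that is positive on the complex lines in $W$. We claim that $\sigma$ extends to a taming form on $T$. By the Hahn-Banach theorem, it suffices that $\sigma$ be positive on every nonzero bivector $\sum v_i\wedge Jv_i$ lying in $\Lambda^2W$.

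Let $\alpha$ be a covector that annihilates $W$. Pairing such a bivector with $\alpha\wedge(\alpha\circ J)$ gives
$$\sum_i\big(\alpha(v_i)^2+\alpha(Jv_i)^2\big)=0 .$$
Hence every $v_i$ and $Jv_i$ lies in $W$, and positivity follows.

Taming extensions form a convex set, open among all extensions. A partition of unity therefore gives a smooth two-form $\theta$ near $P$ that pulls back to $\sigma$ and tames $J(h')$ along $P$.

Let $r$ be a tubular retraction onto $P$, with radial homotopy operator $I$. The closed form $r^*\sigma+dI\theta$ equals $\theta-Id\theta$, which agrees with $\theta$ along $P$. So it tames $J(h')$ near $P$, and in particular it is symplectic there. ∎

### 6.4 The energy function: Lemma 5.2

Properness is the argument of [SY, SU]. Take a sequence in $\mathcal T_g$ with bounded energy. Every essential loop maps to a loop of length at least the systole of $M$. By the collar lemma, the hyperbolic metrics of the sequence have no short geodesics.

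By Mumford compactness, after applying mapping classes $m_\nu$, a subsequence converges in $\mathcal T_g$. The correspondingly reparametrized harmonic maps have bounded energy and a negatively curved target, so a further subsequence converges. These maps are then eventually homotopic to one another. So the $m_\nu$ eventually lie in one coset of $A_G$, which proves properness.

If the curvature of $M$ is at most $-\kappa$, the Gauss equation bounds the area of an immersed minimal surface by $2\pi(2g-2)/\kappa$. So for a regular metric, the critical set is compact modulo $A_G$.

It remains to compare Hessians; see also [EM]. Regard the energy as a function of a pair consisting of a map and a conformal structure. At a conformal minimal immersion, the tangent space to the orbit of the diffeomorphism group lies in the radical of the Hessian. We compute on two complements to this tangent space.

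In the first complement, the map is arbitrary and the conformal structure lies in a slice for $\mathcal T_g$. Negative curvature makes the Hessian positive definite in the direction of the map. So the index and nullity are those of $E$.

In the second complement, the map is the graph of a normal section $n$, and the conformal structure is arbitrary. Let $\mu$ be its Beltrami coefficient relative to the structure induced on the graph. The energy is
$$\int\frac{1+|\mu|^2}{1-|\mu|^2}\,dA_n .$$
Its Hessian is the direct sum of the Jacobi form in $n$ and the positive form $4\int|\mu|^2$.

Thus the index and nullity of $E$ equal those of the Jacobi operator. For a regular metric the critical points are nondegenerate, and so they form finitely many orbits. ∎
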